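\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath, amsthm, amssymb, amsfonts, amsbsy}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\jb}[1]{\langle #1 \rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}
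\baselineskip=18pt

\title[Liouville-Type Theorems with Rotation]{Liouville-Type Theorems for Stationary Navier--Stokes Flows with Rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider smooth stationary flows of a rotating viscous fluid in $\R^3$, described either by the Navier--Stokes--Coriolis equations or by the Navier--Stokes equations around a rigid rotation.
For every nonzero angular velocity we solve two Liouville problems whose non-rotating versions remain open.
First, the deviation from the rigid rotation is constant if its Dirichlet integral is finite, and even if this integral grows like $o(\rho^{1/3})$ on balls of radius $\rho$.
Second, the deviation is constant if it is bounded and axisymmetric, with arbitrary swirl.
Both results come from a Saint-Venant inequality for an energy that is localized in space and in frequency.
\\
\\
\noindent{\bf AMS Subject Classification Number:}
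35Q30, 35B53, 76D03, 76U05
\\
\noindent{\bf keywords:}
Navier--Stokes equations, rotating fluids, Liouville-type theorem, Saint-Venant estimates
\end{abstract}

\maketitle

\section{Introduction}
\label{S1}

This paper concerns smooth solutions on $\R^3$ of the stationary Navier--Stokes equations
\begin{equation}
\label{E11}
-\Delta \bu + \bu \cdot \na \bu + \na \pi = 0, \qquad \dv \bu = 0,
\end{equation}
and of their counterpart in a frame turning with angular velocity $\Omega \in \R^3$,
\begin{equation}
\label{E12}
-\Delta \bu + \bu \cdot \na \bu + 2\Omega \times \bu + \na \pi = 0, \qquad \dv \bu = 0.
\end{equation}
Every rigid motion $\Omega \times x + \bc$ solves \eqref{E11}, and every constant solves \eqref{E12}.
The Liouville problem asks which conditions at infinity exclude all other solutions.
We write $B(\rho)$ for the open ball of radius $\rho$ centered at the origin.

For a fluid that does not rotate, two forms of this problem have long been open.
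The first arises from the work of Leray \cite{Leray}: must a solution of \eqref{E11} with $\na \bu \in L^2(\R^3)$ be constant?
Such a solution satisfies $\bu - \bc \in L^6(\R^3)$ for some vector $\bc$.
The answer is positive if $\bc \ne 0$, see \cite[Section X.7]{Galdi}.
If $\bc = 0$, all known results need a further hypothesis.
Galdi \cite{Galdi} assumed $\bu \in L^{9/2}(\R^3)$.
Logarithmic, Lorentz space and vorticity criteria appear in \cite{CW, KTW1, Wu}, and growth conditions on annuli in \cite{SW, Tsai, CNY}.
Recently Cho and Yang \cite{CY} obtained $\bu = 0$ from
\[
\norm{\bu}_{L^p(B(2\rho) \setminus B(\rho/2))} = O\big(\rho^{\frac{2}{p}-\frac{1}{3}} g(\rho)^{\frac{3}{p}-1}\big),
\qquad
\int_1^\infty \frac{d\rho}{\rho g(\rho)} = \infty,
\]
where $3/2 < p < 3$ and $g \ge 1$ is non-decreasing with $g(\rho) = o(\rho^{1/3})$.

The second problem is whether bounded axisymmetric solutions are constant.
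Koch, Nadirashvili, Seregin and \v{S}ver\'ak \cite{KNSS} proved this for flows without swirl, and for flows that decay like the inverse distance to the axis.
With swirl, the question is open even if the Dirichlet integral is finite.
See \cite{WY} for recent conditional results.

We solve both problems for a rotating fluid, in the following setting.

\begin{assumption}
\label{A1}
Let $\Omega \in \R^3 \setminus \{0\}$, and let $\bv$ be given in one of two ways:
\begin{enumerate}
\item
$\bv = \bu - \Omega \times x$, where $\bu$ is a smooth solution to \eqref{E11};
\item
$\bv = \bu$, where $\bu$ is a smooth solution to \eqref{E12}.
\end{enumerate}
\end{assumption}

Neither of our theorems requires fast rotation or any condition on the pressure.

\begin{theorem}
\label{T1}
Let $\bv$ satisfy Assumption \ref{A1}.
If $\na \bv \in L^2(\R^3)$, then $\bv$ is constant.
More generally, there is an absolute constant $\ep_0 > 0$ such that $\bv$ is constant whenever
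\begin{equation}
\label{E13}
\limsup_{\rho \to \infty} \frac{1}{\rho^{1/3}} \int_{B(\rho)} |\na \bv|^2 \le \ep_0 |\Omega|^{2/3}.
\end{equation}
\end{theorem}

Under axial symmetry, no integrability or decay is needed.

\begin{theorem}
\label{T2}
Let $\bv$ satisfy Assumption \ref{A1}.
If $\bv$ is bounded and axisymmetric about the line $\R\Omega$, with arbitrary swirl, then $\bv$ is constant.
\end{theorem}

Viscous dissipation involves only the symmetric part of $\na \bu$.
For flows with finite dissipation, Theorem \ref{T1} leaves only the case of a fluid at rest at infinity.

\begin{corollary}
\label{C1}
Let $\bu$ be a smooth solution to \eqref{E11} with $\na \bu + (\na \bu)^T \in L^2(\R^3)$.
Then either $\bu$ is a rigid motion, or $\na \bu \in L^2(\R^3)$ and $\bu \in L^6(\R^3)$.
\end{corollary}

\begin{remark}
The field $\bv = \Omega \times x$ is admissible in both cases of Assumption \ref{A1}.
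Hence boundedness in Theorem \ref{T2} cannot be relaxed to linear growth, and some restriction on the growth of the Dirichlet integral is necessary in Theorem \ref{T1}.
We do not know whether the exponent $1/3$ is optimal.
Our proofs say nothing about $\Omega = 0$.
\end{remark}

We take our strategy from \cite{CY}.
There a weighted energy $E(\rho)$ is shown to satisfy $E \lesssim (\rho g E')^\gamma$, and this inequality is integrated against the growth hypothesis.
A cutoff in space alone does not give such an inequality here.
Although the Coriolis force does no work, it creates a pressure one derivative larger than $\bv$ at low frequencies.
Physically, inertial waves of wavenumber $\la$ travel a distance $\la^{-3}$ before they are damped \cite{Greenspan}.
We therefore measure on $B(\rho)$ only the frequencies above a multiple of $\rho^{-1/3}$.
The resulting energy satisfies $4E \le \rho E'$ as soon as the nonlinear transfer across this frequency is small.
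In Theorem \ref{T1} the transfer is small because the resonant set of the linear operator is thin.
In Theorem \ref{T2} it is small because each of its terms contains a radial velocity or an axial derivative, and rotation suppresses both.

Differential inequalities of this Saint-Venant type were used for the Navier--Stokes equations by Ladyzhenskaya and Solonnikov \cite{LS}, and for Liouville theorems in \cite{BGWX, BY}.
Estimates of energy transfer across a frequency go back to \cite{CET, CCFS}, and Tan \cite{Tan} used frequency localization for the Liouville problem.
The decomposition into inertial waves is classical \cite{CDGG, Greenspan}.
Turning a rotation term into a time derivative of a periodic function is a device used by Galdi and Kyed \cite{GK}.
The closest results with rotation that we know are the perturbative existence and uniqueness theory for \eqref{E12} with a force \cite{KY, AA}, and the Liouville theorems for Taylor--Couette flow between two cylinders \cite{KTW2}.
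They do not cover large solutions in $\R^3$.

The paper is arranged as follows.
Section \ref{S2} fixes the notation and defines the energy function.
Section \ref{S3} proves the Saint-Venant inequality.
Theorem \ref{T1} and Corollary \ref{C1} are proved in Section \ref{S4}, and Theorem \ref{T2} in Section \ref{S5}.

\section{Preliminaries}
\label{S2}

We use the following conventions.
\begin{itemize}
\item
$A \lesssim A'$ means $A \le CA'$, and subscripts indicate further dependence of $C$.
The symbol $o(\cdot)$ refers to $\rho \to \infty$.
\item
Let $\jb{x} = (1+|x|^2)^{1/2}$.
For a radius $\rho$ fixed by the context,
\[
\norm{f}_{p,s} = \norm{\jb{x/\rho}^{-s} f}_{L^p(\R^3)}.
\]
In H\"older's inequality the indices $s$ add.
\item
The spectrum of $f$ is the support of $\hat f$.
The spectrum of a product lies in the sum of the spectra.
Functions in dual weighted spaces whose spectra are strictly separated by a sphere about the origin are orthogonal.
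\item
Fix a radial $\varphi \in C_c^\infty(B(2))$ with $\varphi = 1$ on $B(1)$, and put
\[
S_\mu = \varphi(D/\mu), \qquad T_\mu = I - S_\mu, \qquad P_\mu = S_\mu - S_{\mu/2}.
\]
If $\mu' \le \mu/2$, then $S_\mu S_{\mu'} = S_{\mu'}$ and $T_\mu T_{\mu'} = T_\mu$.
\end{itemize}

The first lemma collects weighted forms of standard inequalities.

\begin{lemma}
\label{L1}
Let $s \ge 0$, $1 \le p \le q \le \infty$ and $\mu \rho \ge 1$.
The following hold with constants independent of $\mu$ and $\rho$.
\begin{enumerate}
\item
If $1 + \frac1q = \frac1r + \frac1p$, then $\norm{\mathcal K * f}_{q,s} \lesssim \norm{\jb{x/\rho}^s \mathcal K}_{L^r} \norm{f}_{p,s}$.
\item
If $\Psi \in C_c^\infty(\R^3)$, then $\norm{\na^j \Psi(D/\mu) f}_{q,s} \lesssim_{\Psi,j} \mu^{j + \frac3p - \frac3q} \norm{f}_{p,s}$.
\item
If $\frac1p - \frac1q < \frac13$, then
\[
\norm{\na \Delta^{-1} T_\mu f}_{q,s} \lesssim \mu^{-1 + \frac3p - \frac3q} \norm{f}_{p,s},
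\qquad
\norm{T_\mu f}_{q,s} \lesssim \mu^{-1 + \frac3p - \frac3q} \norm{\na f}_{p,s}.
\]
\item
If $\gamma \le s - \frac12$ and $\norm{f}_{L^p(B(R))} \le A (R/\rho)^\gamma$ for all $R \ge \rho$, then $\norm{f}_{p,s} \lesssim A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $\jb{y} \le 2\jb{x}\jb{x-y}$ and Young's inequality, and it implies (2) by scaling.
The kernel of $\na \Delta^{-1} T_1$ is $O(|x|^{-2})$ near the origin.
It decreases rapidly, because the symbol is smooth and its derivatives of high order are integrable.
Hence it lies in $L^r$ with any polynomial weight for $r < 3/2$.
This gives (3), since $T_\mu f = \dv \Delta^{-1} T_\mu \na f$.
For (4), sum over dyadic annuli.
\end{proof}

We next put the two cases of Assumption \ref{A1} in a common form.
The scaling $\bv \mapsto \gamma \bv(\gamma x)$, $\Omega \mapsto \gamma^2 \Omega$ preserves the equations and the hypotheses of both theorems.
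After a rotation of the axes we may therefore assume $\Omega = \be_3/2$.
Let $O_t$ be the rotation through the angle $t$ about $\be_3$, and set
\[
U_t f(x) = O_t^{-1} f(O_t x), \qquad \cR f = (\be_3 \times x) \cdot \na f - \be_3 \times f,
\]
so that $\frac{d}{dt} U_t f = U_t \cR f$.
Both operators commute with $\curl$ and with radial Fourier multipliers, and they preserve divergence-free fields.
Moreover, $U_t$ preserves the norms $\norm{\cdot}_{p,s}$.
With a suitable pressure $P$, the field $\bv$ solves
\begin{equation}
\label{E21}
-\Delta \bv + a \cR \bv + \bc \cdot \na \bv + \be_3 \times \bv + \bv \cdot \na \bv + \na P = 0, \qquad \dv \bv = 0,
\end{equation}
where $\bc = 0$, and $a = \frac12$ in case (1) and $a = 0$ in case (2).

We shall need to subtract a constant vector $\bc$ from $\bv$.
For $a = 0$ this produces the drift in \eqref{E21}.
For $a = \frac12$, write $\bc = c_3 \be_3 - \frac12 \be_3 \times x_0$ and move the origin to $x_0$, so that only the drift $c_3 \be_3$ remains.
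Thus we study \eqref{E21} with
\[
a = 0 \ \text{ and } \ \bc \in \R^3, \qquad \text{or} \qquad a = \tfrac12 \ \text{ and } \ \bc \in \R \be_3.
\]
Until the end of Section \ref{S3}, $\bv$ is a smooth solution to \eqref{E21} such that
\begin{equation}
\label{E22}
\norm{\na \bv}_{L^2(B(\rho))} = O(\rho^{3/2}),
\qquad
\beta := \limsup_{\rho \to \infty} \rho^{-1/2} \norm{\bv}_{L^6(B(\rho))} < \infty.
\end{equation}
In particular, every term of \eqref{E21} is a tempered distribution.

We now define the energy function.
Take a nonzero radial Schwartz function $\psi \ge 0$ with spectrum in $B(1)$, and let
\[
\chi(x) = \chi_\rho(x) = \big(\psi * \jb{\cdot}^{-10}\big)(x/\rho).
\]
Then $\chi$ is radial, is comparable to $\jb{x/\rho}^{-10}$, satisfies $|\na^j \chi| \lesssim_j \rho^{-j} \chi$, and has spectrum in $B(1/\rho)$.
Given a parameter $K \ge 1$, define for $\rho \ge 1$
\begin{gather*}
\la = \la(\rho) = (K/\rho)^{1/3},
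\qquad
J(\rho) = \int |\na T_{\la(\rho)} \bv|^2 \chi_\rho \, dx, \\
E(\rho) = \int_\rho^\infty \Big(\frac{\rho}{t}\Big)^6 J(t) \frac{dt}{t},
\qquad
\cE = E(\rho)^{1/2}.
\end{gather*}

\begin{lemma}
\label{L2}
The function $E$ is $C^1$, and
\begin{equation}
\label{E23}
E(\rho) = O(\rho^3), \qquad \rho E'(\rho) = 6E(\rho) - J(\rho).
\end{equation}
If $n \ge 1$, $\la\rho \ge 2n$ and $\mu \ge \la/n$, then
\begin{equation}
\label{E24}
\mu \norm{T_\mu \bv}_{2,3} + \norm{\na T_\mu \bv}_{2,3} \lesssim_n \cE.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{L1} and \eqref{E22}, $J(\rho) \lesssim \norm{\na \bv}_{2,5}^2 = O(\rho^3)$.
Dominated convergence shows that $J$ is continuous, and \eqref{E23} follows.

Let $t \ge \rho$ and $t' = 8n^3 t$.
Then $\la(t') \le \mu/2$, so $T_\mu \bv = T_\mu T_{\la(t')} \bv$.
Lemma \ref{L1}(2), with radius $t'$ and $s = 5$, gives $\norm{\na T_\mu \bv}_{L^2(B(t))}^2 \lesssim J(t')$.
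By Fubini's theorem,
\[
\norm{\na T_\mu \bv}_{2,3}^2
\lesssim \int_\rho^\infty \Big(\frac{\rho}{t}\Big)^6 \norm{\na T_\mu \bv}_{L^2(B(t))}^2 \frac{dt}{t}
\lesssim n^{18} E(\rho).
\]
The other term in \eqref{E24} is bounded by applying Lemma \ref{L1}(3) to $T_\mu \bv = T_{\mu/2} T_\mu \bv$.
\end{proof}

\section{Energy estimates}
\label{S3}

In this section $\rho$ is large, $\la = \la(\rho)$, and
\[
\bl = S_\la \bv, \qquad \bh = T_\la \bv, \qquad \bL = S_{\la/4} \bv, \qquad \bH = T_{\la/4} \bv.
\]
The spectrum of $\bL \cdot \na \bL$ lies in $B(\la)$, so
\begin{equation}
\label{E31}
T_\la (\bv \cdot \na \bv) = T_\la (\bv \cdot \na \bH + \bH \cdot \na \bL).
\end{equation}
The energy transfer across the frequency $\la$ is
\[
\Pi(\rho) = \int \big( \bv \cdot \na \bl - S_\la (\bv \cdot \na \bv) \big) \cdot \bh \, \chi \, dx.
\]

\begin{lemma}
\label{L3}
There is an absolute constant $C_0$ such that, for each fixed $K \ge 1$,
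\[
J(\rho) \le C_0 \big( K^{-1} + \beta K^{-1/2} + o(1) \big) E(\rho) + |\Pi(\rho)|.
\]
\end{lemma}

\begin{proof}
Apply $T_\la$ to \eqref{E21}.
The first three terms of \eqref{E21} are divergence free, so
\[
-\Delta \bh + a \cR \bh + \bc \cdot \na \bh + \be_3 \times \bh + T_\la(\bv \cdot \na \bv) + \na (q_1 + q_2) = 0,
\]
where
\[
q_1 = -\dv \Delta^{-1} T_\la (\be_3 \times \bH),
\qquad
q_2 = -\dv \Delta^{-1} T_\la (\bv \cdot \na \bH + \bH \cdot \na \bL).
\]
Multiply by $\bh \chi$ and integrate.
The integrations by parts are justified by inserting $\varphi(x/R)$ and letting $R \to \infty$, since all the integrals below converge absolutely.
The terms with $\cR \bh$ and $\be_3 \times \bh$ vanish, the former because $\chi$ is radial.
Writing
\[
T_\la(\bv \cdot \na \bv) = \bv \cdot \na \bh + \bv \cdot \na \bl - S_\la(\bv \cdot \na \bv),
\]
we obtain
\begin{align*}
J + \Pi
&= \frac12 \int |\bh|^2 (\Delta \chi + \bc \cdot \na \chi)
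+ \int q_1 \bh \cdot \na \chi
+ \int \Big( \frac12 |\bh|^2 \bv + q_2 \bh \Big) \cdot \na \chi \\
&=: I + II + III.
\end{align*}
By \eqref{E24},
\[
|I| \lesssim (1 + |\bc|) \rho^{-1} \la^{-2} E = o(1) E.
\]
Lemma \ref{L1}(3) gives $\norm{q_1}_{2,3} \lesssim \la^{-2} \cE$, and hence
\[
|II| \lesssim \rho^{-1} \la^{-3} E = K^{-1} E.
\]
Let $V = \norm{\bv}_{6,1}$, so that $V \lesssim (\beta + o(1)) \rho^{1/2}$ and $\norm{\na \bL}_{6,1} \lesssim \la V$.
Lemma \ref{L1}(3) and \eqref{E24} give $\norm{\bh}_{12/5,3} \lesssim \la^{-3/4} \cE$ and
\[
\norm{q_2}_{2,4} \lesssim \la^{-1/2} \norm{\bv \cdot \na \bH + \bH \cdot \na \bL}_{3/2,4} \lesssim \la^{-1/2} V \cE.
\]
Therefore $|III| \lesssim \rho^{-1} \la^{-3/2} V E \lesssim (\beta + o(1)) K^{-1/2} E$.
\end{proof}

This yields the Saint-Venant inequality on which both theorems rest.

\begin{lemma}
\label{L4}
Fix $K \ge 1$ with $C_0 (K^{-1} + \beta K^{-1/2}) \le \frac12$.
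If $|\Pi(\rho)| \le E(\rho)$ for all large $\rho$, then $\bv$ is constant.
\end{lemma}

\begin{proof}
Lemma \ref{L3} gives $J \le 2E$ for large $\rho$.
By \eqref{E23},
\[
4E(\rho) \le \rho E'(\rho).
\]
Thus $\rho^{-4} E(\rho)$ is eventually non-decreasing.
It is nonnegative and tends to zero, so $E$ and $J$ vanish for large $\rho$.
Hence $\na \bv = S_\la \na \bv$ for all small $\la$, and the spectrum of $\na \bv$ is contained in $\{0\}$.
So $\bv$ is a polynomial, which must be constant because $\beta < \infty$.
\end{proof}

The transfer can always be estimated by the size of the low frequencies.

\begin{lemma}
\label{L5}
For all large $\rho$, we have $|\Pi(\rho)| \lesssim \la^{-1} \norm{S_{4\la} \bv}_{\infty,1} E(\rho)$.
\end{lemma}

\begin{proof}
Let $Y = \norm{S_{4\la} \bv}_{\infty,1}$.
By Lemma \ref{L1}(2),
\[
\norm{\bL}_{\infty,1} + \la^{-1} \norm{\na \bl}_{\infty,1} + \norm{S_{4\la} \bh}_{\infty,1} \lesssim Y.
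\]
Put $Z = S_\la \dv (\bH \otimes \bH)$.
Since $\bl = \bL + S_\la \bH$ and $S_\la(\bL \cdot \na \bL) = \bL \cdot \na \bL$,
\[
\bv \cdot \na \bl - S_\la (\bv \cdot \na \bv)
= \bL \cdot \na S_\la \bH + \bH \cdot \na \bl - S_\la \dv (\bL \otimes \bH + \bH \otimes \bL) - Z.
\]
The first three terms on the right are bounded by $CY\cE$ in $\norm{\cdot}_{2,4}$.
As $\norm{\bh}_{2,3} \lesssim \la^{-1} \cE$, they contribute at most $C\la^{-1} Y E$ to $\Pi$.
The spectrum of $\chi Z$ lies in $B(4\la)$, so
\[
\Big| \int Z \cdot \bh \chi \Big|
= \Big| \int Z \cdot (S_{4\la} \bh) \chi \Big|
\lesssim Y \norm{Z}_{1,6}
\lesssim Y \la \norm{\bH}_{2,3}^2
\lesssim \la^{-1} Y E.
\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{T1}}
\label{S4}

Assume \eqref{E13} with $\Omega = \be_3/2$.
By Poincar\'e's inequality, the means of $\bv$ over $B(\rho)$ and $B(\rho')$ differ by at most $C \ep_0^{1/2} \rho^{-1/3}$ when $\rho$ is large and $\rho \le \rho' \le 2\rho$.
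Hence the means converge at this rate.
We subtract their limit from $\bv$ as described in Section \ref{S2}.
By the Sobolev--Poincar\'e inequality, we obtain a solution to \eqref{E21} with
\begin{equation}
\label{E41}
\norm{\na \bv}_{L^2(B(\rho))} + \norm{\bv}_{L^6(B(\rho))} \le \eta \rho^{1/6}
\qquad \text{for all } \rho \ge \rho_0,
\end{equation}
where $\eta = C \ep_0^{1/2}$.
We may assume $\eta \le 1$ and $\rho_0 \ge \la_0^{-9}$, where $\la_0 = \frac{1}{4(1+|\bc|)}$.
All implicit constants in this section are absolute.

In the next two lemmas $\la$ and $\rho$ are independent variables.
The first is the point at which rotation is used.

\begin{lemma}
\label{L6}
Let $\la \le \la_0$, $\rho \ge \la^{-3}$ and $\la \le \kappa \le 1$.
If $\bv \cdot \na \bv = F_1 + F_2$, then
\[
\norm{P_\la \bv}_{\infty,2}
\lesssim \la^{1/2} \kappa \norm{\na \bv}_{2,2}
+ \la^{3/2} \kappa^{-1} \norm{F_1}_{2,2}
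+ \la^{21/8} \kappa^{-1/4} \norm{F_2}_{8/7,2}.
\]
\end{lemma}

\begin{proof}
\noindent
\textbf{A representation formula.}
For $\xi \ne 0$ let $\mathbf n = \xi/|\xi|$, and define
\[
\mathbb P_\pm(\xi) z = \tfrac12 \big( z - (\mathbf n \cdot z) \mathbf n \pm i \, \mathbf n \times z \big).
\]
The operators $\mathbb P_\pm(D) P_\la$ annihilate gradients and commute with $U_t$.
If $\mathbf n \cdot z = 0$, then $z = \mathbb P_+ z + \mathbb P_- z$, and
\[
\mathbb P_\pm (\be_3 \times z) = n_3 \mathbb P_\pm (\mathbf n \times z) = \mp i n_3 \mathbb P_\pm z.
\]
Put $\bw_\pm = \mathbb P_\pm(D) P_\la \bv$, so that $P_\la \bv = \bw_+ + \bw_-$.
Apply $\mathbb P_\pm(D) P_\la$ to \eqref{E21} and add $\kappa^2 \bw_\pm$ to both sides.
Since $P_\la = P_\la T_{\la/4}$, this gives
\[
a \cR \bw_\pm + \Lambda_\pm(D) \bw_\pm = \mathbb P_\pm(D) P_\la f,
\qquad
f = \kappa^2 T_{\la/4} \bv - F_1 - F_2,
\]
where
\[
\Lambda_\pm(\xi) = \kappa^2 + |\xi|^2 + i \sigma_\pm(\xi),
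\qquad
\sigma_\pm(\xi) = (|\xi| \bc \mp \be_3) \cdot \mathbf n.
\]
By our restriction on $(a,\bc)$, the operator $U_{at}$ commutes with $\Lambda_\pm(D)$ and is $4\pi$-periodic in $t$.
Thus $U_{at} \bw_\pm$ is a $4\pi$-periodic solution to
\[
(\partial_t + \Lambda_\pm(D)) U_{at} \bw_\pm = \mathbb P_\pm(D) P_\la U_{at} f.
\]
All the symbols are smooth near the annulus $\la/2 \le |\xi| \le 2\la$, and $\operatorname{Re} \Lambda_\pm > 0$.
Duhamel's formula over one period therefore yields
\begin{equation}
\label{E42}
\bw_\pm = \int_0^{4\pi} m_t^\pm(D) U_{at} f \, dt,
\end{equation}
where
\[
m_t^\pm(\xi) = \frac{e^{-(4\pi - t)\Lambda_\pm(\xi)}}{1 - e^{-4\pi \Lambda_\pm(\xi)}}
\big( \varphi(\xi/\la) - \varphi(2\xi/\la) \big) \mathbb P_\pm(\xi).
\]

\noindent
\textbf{Kernel estimates.}
We omit the signs.
The identity $|1 - e^{-b-ib'}|^2 = (1-e^{-b})^2 + 4e^{-b} \sin^2(b'/2)$ shows that on the annulus
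\[
|1 - e^{-4\pi \Lambda}| \gtrsim d(\xi) := \kappa^2 + |\sin 2\pi\sigma(\xi)|.
\]
There we also have $|\na^j \Lambda| \lesssim \la^{-j}$ and $d \ge \la^2$.
Hence
\[
|\na^j m_t| \lesssim \la^{-3j} d^{-1}, \qquad j = 0,1,2.
\]
On each sphere $|\xi| = \text{const}$ in the annulus, $\sigma = \mathbf b \cdot \mathbf n$ for a fixed vector $\mathbf b$ with $\frac12 \le |\mathbf b| \le \frac32$.
For $1 < p \le 2$ it follows that
\[
\int_{|\mathbf n| = 1} d^{-p} \, dS
= \frac{2\pi}{|\mathbf b|} \int_{-|\mathbf b|}^{|\mathbf b|} \frac{ds}{(\kappa^2 + |\sin 2\pi s|)^p}
\lesssim_p \kappa^{2-2p}.
\]
Let $\mathcal K_t$ be the kernel of $m_t(D)$.
Since $\jb{x/\rho}^2 \le 1 + \la^6 |x|^2$, the Hausdorff--Young inequality gives
\[
\norm{\jb{x/\rho}^2 \mathcal K_t}_{L^{p/(p-1)}}
\lesssim \norm{(1 - \la^6 \Delta_\xi) m_t}_{L^p}
\lesssim_p \la^{\frac3p} \kappa^{\frac2p - 2}.
\]
We insert this in \eqref{E42} and use Lemma \ref{L1}(1), with $p = 2$ for the first two terms of $f$ and $p = 8/7$ for the third.
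The bound $\norm{T_{\la/4} \bv}_{2,2} \lesssim \la^{-1} \norm{\na \bv}_{2,2}$ finishes the proof.
\end{proof}

On $B(\la^{-3})$, Bernstein's inequality and \eqref{E41} give only $|S_\la \bv| \lesssim \eta$.
Iterating Lemma \ref{L6} gains a full factor $\la$.

\begin{lemma}
\label{L7}
If $\rho \ge \rho_0$ and $\la^3 \rho \ge 1$, then
\[
\norm{S_\la \bv}_{L^\infty(B(\rho))} \lesssim \eta \la^2 \rho^{1/3}.
\]
\end{lemma}

\begin{proof}
Call such a pair $(\la,\rho)$ admissible, and put
\[
X = \la^{1/2} \rho^{1/6} \ge 1, \qquad y = \la X.
\]
For $0 \le \vartheta \le 1$ and $A \ge 1$, consider the statement
\begin{equation}
\label{E43}
\norm{S_\la \bv}_{L^\infty(B(\rho))} \le A \eta X y^\vartheta
\qquad \text{for all admissible pairs.}
\end{equation}
We must prove it for $\vartheta = 1$.
Lemma \ref{L1} and \eqref{E41} give
\begin{equation}
\label{E44}
\norm{S_\la \bv}_{\infty,1} + \norm{P_\la \bv}_{\infty,1} \lesssim \la^{1/2} \norm{\bv}_{6,1} \lesssim \eta X,
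\end{equation}
so \eqref{E43} holds for $\vartheta = 0$.
The same argument with radius $1/\mu$ shows that $S_\mu \bv \to 0$ locally uniformly as $\mu \to 0$.

Suppose that \eqref{E43} holds for $(\vartheta, A)$.
We show that it holds for $(\vartheta', C_1 A^{1/2})$, where $\vartheta' = (1+\vartheta)/2$ and $C_1$ is absolute.
Fix an admissible pair and set
\[
z = A y^\vartheta, \qquad \kappa = (yz)^{1/2} = A^{1/2} y^{\vartheta'}.
\]
We claim that
\begin{equation}
\label{E45}
\norm{P_\la \bv}_{L^\infty(B(\rho))} \lesssim \eta X \kappa.
\end{equation}
For $\kappa \ge 1$ this follows from \eqref{E44}, so let $\kappa < 1$.
Then $y < 1$, which implies $\la \le \la_0$ and $\la \le y \le \kappa \le z$.
By \eqref{E43}, \eqref{E41} and Lemma \ref{L1}, we have $\norm{S_\la \bv}_{\infty,1} \lesssim \eta X z$ and, for $j \ge 1$,
\[
\norm{P_{2^j \la} \bv}_{\infty,1} \lesssim 2^{2j} \eta X z,
\qquad
\norm{P_{2^j \la} \bv}_{2,1} \lesssim 2^{-j} \la^{-3/2} \eta X.
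\]
Interpolating with the weights $\frac14$ and $\frac34$, and summing the resulting factors $2^{-j/4}$, we find
\[
\norm{T_\la \bv}_{8/3,1} \lesssim \la^{-9/8} \eta X z^{1/4}.
\]
Apply Lemma \ref{L6} with $F_1 = S_\la \bv \cdot \na \bv$ and $F_2 = T_\la \bv \cdot \na \bv$.
Since $\norm{\na \bv}_{2,1} \lesssim \eta \rho^{1/6}$ and $\eta \le 1$,
\[
\norm{P_\la \bv}_{\infty,2}
\lesssim \eta X \Big( \kappa + \frac{yz}{\kappa} + y \Big(\frac{z}{\kappa}\Big)^{1/4} \Big)
\le 3 \eta X \kappa.
\]
This proves \eqref{E45}.

Now $S_\la \bv = \sum_{j \ge 0} P_{\mu_j} \bv$, where $\mu_j = 2^{-j} \la$.
If $\mu_j^3 \rho \ge 1$, use \eqref{E45} for the pair $(\mu_j, \rho)$.
Otherwise use it for the pair $(\mu_j, \mu_j^{-3})$, for which its right side is $\eta A^{1/2} \mu_j^{\vartheta'}$.
Since $\vartheta' \ge \frac12$, in both cases
\[
\norm{P_{\mu_j} \bv}_{L^\infty(B(\rho))} \lesssim 2^{-j/2} A^{1/2} \eta X y^{\vartheta'}.
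\]
Summation gives \eqref{E43} for $(\vartheta', C_1 A^{1/2})$.

Choose an absolute $A \ge C_1^2$ for which \eqref{E43} holds with $\vartheta = 0$.
By induction it holds with the same $A$ for $\vartheta = 1 - 2^{-n}$, and we let $n \to \infty$.
\end{proof}

We can now prove Theorem \ref{T1}.
By \eqref{E41}, condition \eqref{E22} holds with $\beta = 0$, so $K$ in Lemma \ref{L4} can be taken absolute.
Let $\la = \la(\rho)$ with $\rho$ large.
Lemmas \ref{L5}, \ref{L7} and \ref{L1}(4) give
\[
|\Pi(\rho)| \lesssim \eta \la \rho^{1/3} E(\rho) = \eta K^{1/3} E(\rho).
\]
If $\ep_0$ is small enough, then $|\Pi| \le E$, and $\bv$ is constant by Lemma \ref{L4}.
\qed

\begin{proof}[Proof of Corollary \ref{C1}]
Let $\Omega_\rho$ be the mean of $\frac12 \curl \bu$ over $B(\rho)$.
Korn's inequality on balls states that
\[
\norm{\na (\bu - \Omega_\rho \times x)}_{L^2(B(\rho))} \lesssim \norm{\na \bu + (\na \bu)^T}_{L^2(B(\rho))}.
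\]
Comparing $B(\rho)$ with $B(\rho')$ for $\rho \le \rho' \le 2\rho$, we see that $\Omega_\rho = \Omega + O(\rho^{-3/2})$ for some $\Omega \in \R^3$.
Hence $\na(\bu - \Omega \times x) \in L^2(\R^3)$.
If $\Omega \ne 0$, then $\bu$ is a rigid motion by Theorem \ref{T1}.
If $\Omega = 0$, then $\na \bu \in L^2(\R^3)$ and $\bu - \bc \in L^6(\R^3)$ for some $\bc$.
When $\bc \ne 0$, such a solution equals $\bc$ by \cite[Section X.7]{Galdi}.
\end{proof}

\section{Proof of Theorem \ref{T2}}
\label{S5}

Axial symmetry means $\cR \bv = 0$, so \eqref{E21} holds with $a = 0$ and $\bc = 0$.
Recall the interior Stokes estimate \cite{ST}: if $-\Delta \bw + \na q = \dv F + f$ and $\dv \bw = 0$ in $B(2)$, then
\[
\norm{\na \bw}_{L^2(B(1))} \lesssim \norm{\bw}_{L^2(B(2))} + \norm{F}_{L^2(B(2))} + \norm{f}_{L^2(B(2))}.
\]
Applied to the translates of the bounded field $\bv$, it gives \eqref{E22}.
Fix $K$ as in Lemma \ref{L4}.
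It suffices to show that
\begin{equation}
\label{E51}
|\Pi(\rho)| \le o(1) \cE^2.
\end{equation}
In this section $\rho$ is large, $\la = \la(\rho)$, $\norm{\cdot} = \norm{\cdot}_{2,3}$, and constants may depend on $K$ and $\norm{\bv}_{L^\infty}$.

Write an axisymmetric field in cylindrical coordinates as $f = f^r + f^\theta + f_3 \be_3$, where $f^r = f_r \be_r$ and $f^\theta = f_\theta \be_\theta$.
Reflection in a plane through the axis changes the sign of $f^\theta$ and fixes the other two parts.
Hence radial Fourier multipliers commute with $f \mapsto f^\theta$ and $f \mapsto f^r$.
The axisymmetric gradient $\na P$ has no azimuthal part, because $P$ is single valued.
The azimuthal part and the curl of \eqref{E21} therefore read
\begin{equation}
\label{E52}
\be_3 \times \bv^r = (\Delta \bv - \bv \cdot \na \bv)^\theta,
\qquad
\partial_3 \bv = \curl (\bv \cdot \na \bv - \Delta \bv).
\end{equation}

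To describe the structure of the nonlinear term, put
\[
M(f) = |f| + \la^{-1} |\na f|,
\qquad
N(f) = \la |f^r| + |\na f^r| + |\partial_3 f|.
\]
For axisymmetric $f$ and $g$,
\begin{equation}
\label{E53}
f \cdot \na g = Q - \phi \be_r,
\qquad
Q = f^r \cdot \na g + f_3 \partial_3 g + \frac{f_\theta g_r}{r} \be_\theta,
\qquad
\phi = \frac{f_\theta g_\theta}{r}.
\end{equation}
We have $|g_r|/r \le |\na g^r|$, $|g_\theta|/r \le |\na g|$ and $\curl(\phi \be_r) = \partial_3 \phi \, \be_\theta$.
Consequently,
\begin{align}
\label{E54}
|Q| + \la^{-1} |\curl (\phi \be_r)| &\lesssim N(f) M(g) + M(f) N(g), \\
\label{E55}
|(f \cdot \na g) \cdot k| &\lesssim \big( |f^r| |k| + |f| |k^r| \big) |\na g| + |f| |k| N(g),
\end{align}
where $k$ is a third axisymmetric field.

We call $f = \Psi(D/\la) \bv$ a \emph{low field} if $\Psi \in C_c^\infty(\R^3)$ is radial and independent of $\rho$.
We call it a \emph{band field} if, in addition, $\Psi$ vanishes near the origin.

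\begin{lemma}
\label{L8}
The following estimates hold, with constants depending on $\Psi$.
\begin{enumerate}
\item
Low fields satisfy $\norm{M(f)}_{L^\infty} \lesssim 1$ and $\norm{N(f)}_{L^\infty} \lesssim \la^2$.
Moreover, $\norm{N(S_{\la/m} \bv)}_{L^\infty} \lesssim \la^2/m$ uniformly in $m \ge 1$.
\item
The field $\bh = T_\la \bv$ satisfies $\norm{\bh^r} \lesssim \cE$.
\item
Band fields satisfy $\norm{M(f)} \lesssim \la^{-1} \cE$ and $\norm{N(f)} \le o(1) \la \cE$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\mu \le 1$, apply $\Psi(D/\mu)$ to \eqref{E52} and write $\bv \cdot \na \bv = \dv(\bv \otimes \bv)$.
For $f = \Psi(D/\mu) \bv$ this gives
\[
\mu \norm{f^r}_{L^\infty} + \norm{\na f^r}_{L^\infty} + \norm{\partial_3 f}_{L^\infty} \lesssim \mu^2.
\]
Taking $\mu = \la$ and $\mu = \la/m$ proves the bounds for $N$ in (1).
The bounds for $M$ in (1) and (3) follow from Lemma \ref{L1}(2) and \eqref{E24}.

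Identity \eqref{E31} with $\la/n$ in place of $\la$, together with \eqref{E24} and the boundedness of $\bv$, shows that
\begin{equation}
\label{E56}
\norm{T_{\la/n} (\bv \cdot \na \bv)} \lesssim_n \cE.
\end{equation}
Applying $S_1 T_\la$ to the first equation in \eqref{E52}, we get $\norm{S_1 \bh^r} \lesssim \cE$.
Also $\norm{T_1 \bh^r} \le \norm{T_1 \bv} \lesssim \cE$ by \eqref{E24}.
This proves (2).

Let $f = \Psi(D/\la) \bv$ be a band field, and put $G = \Psi(D/\la)(\bv \cdot \na \bv)$.
By \eqref{E52} and Lemma \ref{L1}(2),
\begin{equation}
\label{E57}
\norm{N(f)} \lesssim \la^2 \cE + \la \norm{G^\theta} + \norm{\curl G}.
\end{equation}
From \eqref{E56} we have $\norm{G} \lesssim \cE$.
Thus every band field obeys the preliminary bound
\begin{equation}
\label{E58}
\norm{N(f)} \lesssim \la \cE.
\end{equation}

To improve it, fix $m \ge 1$ and let $\bw = S_{m\la} \bv$.
Write $G = G_1 + G_2$, where
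\[
G_1 = \Psi(D/\la) \dv (\bv \otimes \bv - \bw \otimes \bw),
\qquad
G_2 = \Psi(D/\la) (\bw \cdot \na \bw).
\]
By \eqref{E24}, with a constant independent of $m$,
\[
\la \norm{G_1} + \norm{\curl G_1} \lesssim \la^2 \norm{T_{m\la} \bv} \lesssim \la \cE / m.
\]
Choose $n$ so that $\Psi = 0$ on $B(4/n)$, and split $\bw = \bw_0 + \bw_1$, where $\bw_0 = S_{\la/n} \bv$.
Then $\bw_1$ is a band field, and
\[
G_2 = \Psi(D/\la) (\bw \cdot \na \bw_1 + \bw_1 \cdot \na \bw_0).
\]
Each of these two products involves two low fields, one of which is a band field.
Decompose it by \eqref{E53}.
By \eqref{E54}, \eqref{E58} and the bounds already proved, placing the band field in $\norm{\cdot}$ and the other field in $L^\infty$,
\[
\norm{Q} + \la^{-1} \norm{\curl (\phi \be_r)} \lesssim_m \la \cE.
\]
As $\Psi(D/\la)(\phi \be_r)$ has no azimuthal part, we conclude that
\[
\la \norm{G_2^\theta} + \norm{\curl G_2} \lesssim_m \la^2 \cE.
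\]
Now \eqref{E57} gives $\norm{N(f)} \le (C/m + C_m \la) \la \cE$.
Letting $\rho \to \infty$ and then $m \to \infty$ proves (3).
\end{proof}

We prove \eqref{E51} in three steps.
From now on $\bL = S_{\la/8} \bv$, and
\[
\tau(f,g,k) = \int (f \cdot \na g) \cdot k \, \chi \, dx.
\]

\noindent
\textbf{Rewriting the transfer.}
Let $\tilde\bh = S_\la \bh$ and $\Xi = \na S_\la(\chi \bh) - \chi \na \tilde\bh$.
Integrating by parts in the second term of $\Pi$ gives
\begin{equation}
\label{E59}
\Pi = \tau(\bv, \bl, \bh) + \tau(\bv, \tilde\bh, \bv) + \int (\bv \otimes \bv) : \Xi.
\end{equation}
If $\Phi_\la$ is the kernel of $S_\la$, then
\[
\Xi(x) = \int \big( \chi(y) - \chi(x) \big) \, \bh(y) \otimes \na \Phi_\la(x-y) \, dy.
\]
Since $|\chi(y) - \chi(x)| \lesssim \rho^{-1} |x-y| \jb{(x-y)/\rho}^{10} \chi(x)$, Lemma \ref{L1}(1) yields $\norm{\Xi/\chi} \lesssim \rho^{-1} \norm{\bh}$.
The spectrum of $\Xi$ lies in $\{|\xi| \ge \la - 1/\rho\}$, so $\Xi$ is orthogonal to $\bL \otimes \bL$.
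Also $|\bv \otimes \bv - \bL \otimes \bL| \lesssim |T_{\la/8} \bv|$.
The last term in \eqref{E59} is therefore at most $C \rho^{-1} \la^{-2} \cE^2 = o(1) \cE^2$.

\noindent
\textbf{High frequencies.}
Fix $n \ge 8$, and put $\bw = S_{n\la} \bv$ and $\zeta = T_{n\la} \bv$.
The first two terms in \eqref{E59} have the form $\tau(\bw + \zeta, g, k + \zeta)$, with
\[
(g,k) = (\bl, \bw - \bl) \qquad \text{or} \qquad (g,k) = (\tilde\bh, \bw).
\]
The spectrum of $\chi \na g$ lies in $B(3\la)$, and that of $\zeta$ lies outside $B(n\la)$.
Let $\zeta' = T_{n\la/4} \bw$, which also equals $T_{n\la/4} k$.
By orthogonality,
\[
\tau(\bw + \zeta, g, k + \zeta)
= \tau(\bw, g, k) + \tau(\zeta, g, \zeta') + \tau(\zeta', g, \zeta) + \tau(\zeta, g, \zeta).
\]
We have $\zeta = T_{n\la} \bh$ and $\zeta' = S_{n\la} T_{n\la/4} \bh$.
So \eqref{E24} and Lemma \ref{L8}(2) give, uniformly in $n$,
\[
\norm{\zeta} + \norm{\zeta'} \lesssim \frac{\cE}{n\la},
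\qquad
\norm{\zeta^r} + \norm{(\zeta')^r} \lesssim \cE.
\]
The field $g$ does not depend on $n$, and Lemma \ref{L8}(1) gives $|\na g| \lesssim \la$ and $N(g) \lesssim \la^2$.
By \eqref{E55}, the three terms containing $\zeta$ are bounded by $C \cE^2/n$, with $C$ independent of $n$.

\noindent
\textbf{Low frequencies.}
It remains to estimate $\tau(\bw, g, k)$ for fixed $n$.
One of its arguments, either $\bw - \bl$ or $\tilde\bh$, is a band field with spectrum outside $B(\la)$.
Each of the other two is the sum of $\bL$ and a band field.
The term that contains $\bL$ twice vanishes by orthogonality.
We are left with three terms $\tau(f_1,f_2,f_3)$, in which at most one argument is $\bL$ and the others are band fields.
By \eqref{E55},
\[
|\tau(f_1,f_2,f_3)| \lesssim \sum_{i=1}^3 \int N(f_i) \prod_{j \ne i} M(f_j) \, \chi \, dx.
\]
\begin{itemize}
\item
If $f_i$ is a band field, then so is at least one other $f_j$.
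Place these two factors in $\norm{\cdot}$ and the third in $L^\infty$.
By Lemma \ref{L8}, the $i$-th integral is at most $o(1) \cE^2$.
\item
If $f_i = \bL$, then both other arguments are band fields.
For $m \ge 8$, write $\bL$ as the sum of $S_{\la/m} \bv$ and a band field.
By Lemma \ref{L8} and the preceding case, the $i$-th integral is at most $(C_n/m + o(1)) \cE^2$.
Since $m$ is arbitrary, it is at most $o(1) \cE^2$.
\end{itemize}

Altogether, $|\Pi| \le (C/n + o(1)) \cE^2$ for every $n \ge 8$.
This proves \eqref{E51}, and $\bv$ is constant by Lemma \ref{L4}.
\qed

\end{document}
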